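\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{A real-analytic universal ideal dynamo on the three-torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

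\begin{abstract}
We construct a real-analytic, time-periodic, divergence-free velocity field on the three-torus, with finitely many spatial Fourier modes, under which every non-zero divergence-free magnetic field in $L^1$ grows exponentially at a common rate. The previously known deterministic example is only Lipschitz. We also give smooth examples on every closed connected three-manifold and in every bounded domain. The time-one map has two positive Lyapunov exponents almost everywhere, and an orientation obstruction prevents its stable line field from carrying a divergence-free vector field. For the time-reversed flows, some bounded divergence-free field decays exponentially in every $L^p$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{s:intro}

A weak magnetic field in a perfectly conducting fluid obeys the ideal induction equation
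\begin{equation}\label{eq:ind}
\partial_tB+(u\cdot\nabla)B=(B\cdot\nabla)u,\qquad \dv B=0,\qquad B(0,\cdot)=B_0 .
\end{equation}
Here $u$ is a given divergence-free velocity on $\T^3=\R^3/\Z^3$ or, more generally, on a Riemannian three-manifold. In terms of the flow $\phi_t$ of $u$, the solution is
\begin{equation}\label{eq:cauchy}
B(t,\phi_t(x))=D\phi_t(x)B_0(x).
\end{equation}

The dynamo problem asks for velocities that make the magnetic energy grow exponentially; see \cite{AK} for background. Its resistive version has advanced quickly. After the Lipschitz fast dynamos of \cite{CZSV1,Niebel} and the smooth random one of \cite{Rowan}, Coti Zelati, Sorella and Villringer \cite{CZSV2} constructed smooth autonomous fast dynamos on $\T^3$. These results produce \emph{some} growing datum. We are concerned with the ideal equation, and with growth of \emph{all} data.

\begin{definition}[{\cite[Definition 1.1]{NF}}]
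A velocity $u$ is a \emph{universal ideal dynamo} if each non-zero divergence-free $B_0\in L^2$ admits $C,\lambda>0$ with $\|B(t)\|_{L^2}\ge C\e^{\lambda t}$ for all $t\geq0$.
\end{definition}

A steady velocity never has this property, since $B=u$ is a steady solution. This excludes the autonomous flows of \cite{CZSV2} and the smooth autonomous exponential mixer of \cite{JZ}, and makes time-periodic velocities the natural class. For random velocities, growth is known in expectation \cite{BR}, and almost surely once the datum has been fixed \cite{CZNF}.

The closest result to ours is due to Navarro-Fern\'andez \cite[Theorem 1.1]{NF}. He showed that three alternating tent-shaped shears of large amplitude form a time-periodic universal ideal dynamo on $\T^3$, with growth in every $L^p$. That velocity is Lipschitz but not $C^1$, and the corners of the tents are essential to the proof. They keep the slope of each shear away from zero, which makes the time-one map uniformly hyperbolic. Any smoothing introduces points of zero slope. As far as we know, no deterministic universal ideal dynamo of class $C^1$ on $\T^3$ has been available.

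\subsection{The velocity field and main results}

Our main theorem shows that regularity is no obstruction.

\begin{theorem}\label{thm:main}
There is a real-analytic divergence-free field $u:\R\times\T^3\to\R^3$, one-periodic in time and a trigonometric polynomial of fixed degree in space, with the following property. There are $\lambda>0$ and a norm $\|\cdot\|_*$ on the space of divergence-free $L^1$ fields such that every solution of \eqref{eq:ind} satisfies
\[
\|B(t)\|_{L^p}\geq \|B_0\|_*\,\e^{\lambda t}\qquad\text{for all }t\ge0\text{ and }1\le p\le\infty .
\]
In particular, $u$ is a universal ideal dynamo. Its time-one map is Bernoulli, with Lyapunov exponents $\lambda_1\ge\lambda_2>0>\lambda_3$, and one may take any $\lambda\in(0,\lambda_2)$.
\end{theorem}

The geometry of the torus is not needed for a $C^\infty$ example.

\begin{theorem}\label{thm:domain}
Let $O$ be a non-empty connected open subset of a closed Riemannian three-manifold $M$, possibly $O=M$. There are a $C^\infty$ time-periodic divergence-free field $u$ on $M$, vanishing outside $O$, a number $\lambda>0$, and a norm $\|\cdot\|_*$ on the fields in $L^1(O)$ that are divergence-free in $O$, such that
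\[
\|B(t)\|_{L^1(O)}\ge\|B_0\|_*\,\e^{\lambda t}\qquad\text{for all }t\ge0 .
\]
\end{theorem}

This covers every bounded domain of $\R^3$, viewed inside a large flat torus. No boundary condition is imposed on $B_0$. In the opposite direction we have a general statement.

\begin{theorem}\label{thm:decay}
Let $u$ be a $C^\infty$ time-periodic divergence-free field on a closed three-manifold. Suppose that its middle Lyapunov exponent is negative on a set of positive volume. Then there are a non-zero divergence-free $B_0\in L^\infty$ and $C,\kappa>0$ with
\[
\|B(t)\|_{L^p}\le C\e^{-\kappa t}\|B_0\|_{L^p}\qquad\text{for all }t\ge0\text{ and }1\le p\le\infty .
\]
This applies to the time reversals $-u(-t,x)$ of the fields in Theorems \ref{thm:main} and \ref{thm:domain}.
\end{theorem}

Thus the decay result \cite[Theorem 1.2]{NF} also holds for an analytic flow on $\T^3$, and for a smooth flow in a ball. Moreover, $\lambda_2\ge0$ almost everywhere is necessary for a smooth time-periodic universal ideal dynamo.

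\begin{remark}
The norm is $\|B_0\|_*=\int c(x)\dist(B_0(x),E^s(x))\,\dd x$, where $E^s$ is the stable line field and $0<c\le1$. It is continuous on $L^1$, so the lower bound is uniform on $L^1$-compact sets of non-zero data. Our construction does not give explicit Fourier coefficients, it does not produce an open set of velocities, and it says nothing about positive resistivity.
\end{remark}

We keep the two-step plan of \cite{NF}: show that only one direction fails to expand, then show that no divergence-free field points in that direction. Both steps need new arguments, because our time-one map is tangent to the identity along finitely many circles and is only non-uniformly hyperbolic.

For the first step we slow down a pseudo-Anosov map, following Katok \cite{Katok} and Gerber--Katok \cite{GK}, and multiply it by the identity of a circle. A quarter turn in one small ball then exchanges the expanding and neutral directions. Trading expansion between these directions is an idea of Shub and Wilkinson \cite{SW}. Dolgopyat and Pesin \cite{DP} used it to build smooth Bernoulli maps with non-zero exponents on every compact manifold of dimension at least two. We need finer geometric information, and stability under perturbation, so we give a separate construction. It uses a quadratic form in the manner of \cite{Woj}, and a Hopf argument related to \cite{BDP}. Passing to an analytic map by fixing finitely many derivatives on the singular set is Gerber's idea \cite{Gerber} in dimension two. The transfer to other manifolds follows \cite{Katok,BFK}.

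For the second step, the bunching inequality of \cite{NF} is unavailable, as there is no uniform contraction. Instead we decompose the magnetic field into field lines \cite{Smirnov,AGS}. A divergence-free field tangent to $E^s$ would orient the stable curves. Ergodic theory forces all these oriented curves to cross a certain small surface in the same direction, whereas each of them crosses it in both.

\emph{Outline:} Section \ref{s:cone} constructs a model map and states its cone condition. Section \ref{s:split} deduces hyperbolicity and conditional growth, and Section \ref{s:kernel} excludes fields in the stable bundle. Section \ref{s:real} constructs the velocities and proves Theorems \ref{thm:main} and \ref{thm:domain}. Section \ref{s:decay} proves Theorem \ref{thm:decay}.

\emph{Notation:} We write $\T=\R/\Z$. ``Almost every leaf'' means the leaf through almost every point. Constants $c,C>0$ may change from line to line.

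\section{The cone condition}\label{s:cone}

\subsection{Flat coordinates}

Let $S$ be the sphere or the two-torus, and let $g$ be an orientation-preserving pseudo-Anosov map of $S$ relative to a finite set $P$; see \cite{FM}. Thus $S\setminus P$ has \emph{flat coordinates} $(\xi,\eta)$ with transition maps $\pm\mathrm{id}+\text{const}$. Near $p\in P$ the surface is a flat cone of angle $n_p\pi$, with $n_p\ge1$ an integer. Moreover $g(P)=P$ and
\[
Dg=\pm\operatorname{diag}(\Lambda,\Lambda^{-1}),\qquad\Lambda>1 .
\]
We normalise the flat area to be one. Passing to a power of $g$, which leaves the flat structure unchanged, we may take $\Lambda$ as large as we wish and assume that $g$ fixes all points of $P$ and all their prongs. Near $P$, the map $g$ is then the time-$\log\Lambda$ map of $X=\xi\partial_\xi-\eta\partial_\eta$.

On the sphere we take the quotient by $\pm1$ of a hyperbolic toral automorphism; here $P$ has four points, all with $n_p=1$. On the torus we take $g$ \emph{homotopic to the identity}. Such maps exist by Kra's theorem \cite[Theorem 14.6]{FM}: pushing a point along a filling loop of the once-punctured torus gives a pseudo-Anosov class of the twice-punctured torus. In this case too, some $n_p$ equals $1$. Otherwise the Gauss--Bonnet formula $\sum(2-n_p)=0$ would make $S$ a flat torus and $g$ a hyperbolic affine map, which is not homotopic to the identity.

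Let $\widehat S\to S$ be the branched double cover on which $\dd\eta$ is single-valued. It is connected, because some $n_p$ is odd. No vertical segment (one with $\dd\xi=0$) joins points of $P$, since $g$ would shrink it indefinitely. Hence every vertical half-line in $\widehat S$ is dense \cite[Section 1]{MT}.

Fix $\varrho\in(0,1/10)$ and two disjoint flat squares $U_1,U_2$ at positive distance from $P$, each identified with $(-4\varrho,4\varrho)^2$. Then fix $r_0\le\varrho/100$ so small that:
\begin{itemize}
\item the discs of radius $4r_0$ about the points of $P$ are disjoint cones that miss $U_1\cup U_2$;
\item each point at distance at least $2r_0$ from $P$ is the centre of an embedded flat disc of radius $r_0$.
\end{itemize}
Put $S_0=\{\dist(\cdot,P)\ge r_0\}$. In the cones we normalise $\xi+i\eta=r\e^{i\theta}$, with $r$ the distance to the vertex. Consequently:
\begin{equation}\label{eq:escape}
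\text{along a curve within distance $r\le 4r_0$ of $P$, both $\xi$ and $\eta$ vary by at most $2r$.}
\end{equation}

\begin{lemma}\label{lem:dense}
For every $\delta>0$ there is $L$ with the following property. If a regular $C^1$ curve in $S\setminus P$ has length at least $L$ and satisfies $|\dd\xi|\le|\dd\eta|/L$, then its lift with $\dd\eta>0$ is $\delta$-dense in $\widehat S$.
\end{lemma}

\begin{proof}
Otherwise a sequence of counterexamples with $L\to\infty$, parametrised by arclength, has a limit $\gamma:[0,\infty)\to\widehat S$ that avoids an open ball. Away from the preimage of $P$, the limit is vertical and has unit speed. By \eqref{eq:escape} it cannot rest at a point over $P$. It therefore meets such points at most once, and so it contains a vertical half-line. This half-line is dense, a contradiction.
\end{proof}

\subsection{The model map}

Let $\Omega=(S\setminus P)\times\T$, with coordinates $(\xi,\eta,z)$, and define on tangent vectors
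\[
|v|_\perp^2=\dd\xi(v)^2+\dd z(v)^2,\qquad |v|^2=|v|_\perp^2+\dd\eta(v)^2,\qquad Q(v)=|v|_\perp^2-\dd\eta(v)^2 .
\]
Unless stated otherwise, lengths refer to $|\cdot|$. We put $q(v)=|Q(v)|^{1/2}$ and call $\int q(\gamma')$ the \emph{$q$-length} of a curve $\gamma$.

Choose $\eps<r_0\Lambda^{-3}$ and a smooth function $\psi:S\setminus P\to(0,1]$. We require that $\psi=1$ outside the $\eps$-discs about $P$, that $\psi$ be a non-decreasing function of $r$ in each of them, and that
\[
\omega=\psi^{-1}\,\dd\xi\wedge\dd\eta
\]
have total area at most $2$. The profiles will be specified in Section \ref{s:real}.

Let $G$ be the time-$\log\Lambda$ map of $\psi X$ where $r<\Lambda^2\eps$, and let $G=g$ outside the discs $r\le\Lambda\eps$. The two definitions agree on the overlap. They give an $\omega$-preserving diffeomorphism of $S\setminus P$ with $G^{\pm1}=g^{\pm1}$ near $S_0$. We also write $G$ for $G\times\mathrm{id}$ on $\Omega$, and $m$ for the normalised measure $\omega\wedge\dd z$.

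\begin{lemma}\label{lem:G}
There is a continuous function $c>0$ on $\Omega$ such that
\[
Q(DG\,v)\ge Q(v)+c(x)\bigl(\dd\xi(v)^2+\dd\eta(v)^2\bigr),\qquad v\in T_x\Omega .
\]
\end{lemma}

\begin{proof}
This is clear where $G=g$. For a solution $v$ of the variational equation of $\psi X$, direct differentiation gives
\begin{equation}\label{eq:var}
\frac{\dd}{\dd t}Q(v)=2\psi\,(v_\xi^2+v_\eta^2)+\frac{2\psi'(r)}{r}\,(\xi v_\xi+\eta v_\eta)^2 .
\end{equation}
Since $\psi>0$ and $\psi'\ge0$, integration proves the claim.
\end{proof}

Next we define a diffeomorphism $h$ supported in $(U_1\cup U_2)\times\T$. In $U_1\times\T$ let $V_s=\{\xi^2+\eta^2+z^2\le s^2\}$. There $h$ rotates the $(\xi,z)$-plane by an angle that depends smoothly on $\xi^2+\eta^2+z^2$, equals $\pi/2$ on $V_{2\varrho}$, and vanishes outside $V_{3\varrho}$. In $U_2\times\T$ we set
\[
h(\xi,\eta,z)=(\xi,\eta,z+\vartheta(\xi,\eta)),
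\]
where $\vartheta\in C_c^\infty(U_2)$ is odd in $\eta$ and equals $\eta/\varrho$ on $[-2\varrho,2\varrho]^2$.

The map $h$ preserves $m$ and $\eta$, and it does not depend on $\Lambda$. Fix a bound $C_h\ge1$ for $\|Dh^{\pm1}\|$ and put $a_0=1/(4C_h^2)$. The model map is
\[
f_0=G\circ h\circ G .
\]

\subsection{Verification of the cone condition}

Take a point of $\Omega$ whose projection is at distance at least $2r_0$ from $P$, and use flat coordinates centred there. A \emph{wall} is a $C^1$ graph
\[
\eta=w(\xi,z),\qquad \xi^2+z^2\le(r_0/4)^2,\qquad w(0)=0,\quad|\nabla w|<1 .
\]
An oriented curve \emph{crosses the wall in both directions} if it meets the wall transversally at one point where $\dd\eta>0$ and at another where $\dd\eta<0$.

\begin{definition}\label{def:cone}
A diffeomorphism $f$ of $\Omega$ satisfies the \emph{cone condition} if the following hold.
\begin{enumerate}
\item[(C1)] For each $x\in\Omega$ there is $a\in[a_0,1]$ with $Q(Df\,v)>aQ(v)$ for all non-zero $v\in T_x\Omega$.
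\item[(C2)] If $x\in G(V_{2\varrho})$, $0\ne v\in T_x\Omega$ and $Q(Df^{-1}v)\ge0$, then
\[
Q(v)>\tfrac12\Lambda^2\,Q(Df^{-1}v),\qquad \max\{|v|^2,|DG^{-1}v|^2\}<2Q(v).
\]
\item[(C3)] If $\Gamma\subset S_0\times\T$ is a $C^1$ curve of length $r_0$ with $Q(\Gamma')<0$, then $f^{-1}\Gamma$ crosses every wall in both directions.
\end{enumerate}
\end{definition}

The inequality in (C1) is open in $x$ and convex in $a$. By a partition of unity, we may take $a$ to be a continuous function of $x$.

\begin{proposition}\label{prop:cone}
For all large $\Lambda$, and any $\psi$ as above, $f_0$ satisfies the cone condition. Conditions \textup{(C2)} and \textup{(C3)} also hold for every $f$ such that $f^{-1}$ is sufficiently $C^1$-close to $f_0^{-1}$ on a suitable compact subset of $\Omega$.
\end{proposition}

\begin{proof}
(C1). If $G(x)\notin\supp h$, then $f_0=G^2$ near $x$. By Lemma \ref{lem:G} we may take $a=1-\frac12\min\{c(x),1\}$. If $G(x)\in\supp h$, both factors $G$ are linear at the relevant points. Since $h$ preserves $\eta$,
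\[
|Df_0v|_\perp\ge C_h^{-1}|v|_\perp-C_h\Lambda^{-1}|\dd\eta(v)|,\qquad |\dd\eta(Df_0v)|=\Lambda^{-2}|\dd\eta(v)| .
\]
Hence
\[
Q(Df_0v)-a_0Q(v)\ge a_0|v|_\perp^2+\bigl(a_0-C_h^2\Lambda^{-2}-\Lambda^{-4}\bigr)\dd\eta(v)^2,
\]
which is positive definite for large $\Lambda$.

(C2). Put $v^0=Df_0^{-1}v$. Up to the signs of the components,
\[
DG^{-1}v=(v^0_z,\ \Lambda^{-1}v^0_\eta,\ \Lambda v^0_\xi),\qquad v=(\Lambda v^0_z,\ \Lambda^{-2}v^0_\eta,\ \Lambda v^0_\xi).
\]
If $Q(v^0)\ge0$, then $Q(v)\ge(\Lambda^2-1)|v^0|_\perp^2$, while $|v|^2$ and $|DG^{-1}v|^2$ are at most $(\Lambda^2+1)|v^0|_\perp^2$. This gives (C2) for $\Lambda\geq2$. The inequalities are strict on a compact set of unit vectors, so they survive perturbation.

(C3). Write $f^{-1}=G^{-1}k^{-1}G^{-1}$, where $k^{-1}$ is $C^1$-close to $h^{-1}$ on $[-2\varrho,2\varrho]^2\times\T\subset U_2\times\T$. The curve $G^{-1}\Gamma$ has $\eta$-extent at least $\Lambda r_0/\sqrt2$, and $|\dd\xi|,|\dd z|\le|\dd\eta|/\Lambda$ along it. Apply Lemma \ref{lem:dense} to its projection, after removing a piece of length $2\varrho$ at each end. For large $\Lambda$ we find a subarc $\Gamma_1\subset U_2\times\T$ that is a graph over $|\eta|\le\varrho$ and has $|\xi|\le\varrho/2$.

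Near $\Gamma_1$ we have $h^{-1}(\xi,\eta,z)=(\xi,\eta,z-\eta/\varrho)$. So $k^{-1}\Gamma_1$ lies in $U_2\times\T$, satisfies $|\dd\xi|+|\dd z|\le(2/\varrho)|\dd\eta|$, and its coordinate $z$ varies by more than $3/2$. Given a wall with centre $(p_*,z_*)$, this curve therefore has a subarc $\Gamma_2$ of $\eta$-extent at least $\varrho r_0/40$ on which $|z-z_*|\le r_0/20$.

The curve $G^{-1}\Gamma_2\subset f^{-1}\Gamma$ has the same $z$-range. Its length is at least $c\Lambda$ and its slopes are at most $C/\Lambda$, with $c,C$ depending only on $\varrho$ and $r_0$. We remove its ends and apply Lemma \ref{lem:dense} with $\delta=r_0/20$, at both lifts of $p_*$. In the coordinates of the wall we obtain two subarcs, one with $\dd\eta>0$ and one with $\dd\eta<0$. Each is a graph over $|\eta|\le r_0/2$ with $|\xi|,|z|\le r_0/10$. Along each of them $\eta-w(\xi,z)$ changes sign, so both meet the wall. The intersections are transverse, since $Q<0$ along the arcs and $Q>0$ on the tangent planes of the wall.
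\end{proof}

From now on $\Lambda$ is fixed so large that Proposition \ref{prop:cone} applies and
\begin{equation}\label{eq:large}
\varrho^3\log(\Lambda/\sqrt2)+\tfrac12\log a_0>1 .
\end{equation}

\section{Hyperbolic splitting and conditional growth}\label{s:split}

In this section and the next, $\Omega$ is embedded as an open subset of a closed Riemannian three-manifold $M$, in such a way that $m$ is proportional to the volume. The map $f$ is a $C^\infty$ volume-preserving diffeomorphism of $M$ with $f(\Omega)=\Omega$, and it satisfies the cone condition. We write $d$ for the Riemannian distance and $\lambda_1\ge\lambda_2\ge\lambda_3$ for the Lyapunov exponents. The flat and Riemannian metrics are equivalent on compact subsets of $\Omega$.

\subsection{Results from Pesin theory}

We use the following facts, valid for any smooth volume-preserving diffeomorphism of $M$; see \cite{Pesin,Ruelle,PS} and \cite[Chapters 7--9]{BP}. Suppose that, on an invariant set, the $j$ smallest exponents are negative and strictly below the others. Let $E(x)$ be the sum of their Oseledets spaces.

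\begin{enumerate}
\item[(P1)] Almost every point $x$ of that set lies on a smooth injectively immersed $j$-dimensional leaf $W(x)$ tangent to $E(x)$. The leaves form an invariant partition, and their compact subsets shrink exponentially under iteration. One has $W(x)=\bigcup_nf^{-n}W_\loc(f^nx)$. On compact sets of nearly full measure, called \emph{blocks}, the discs $W_\loc$ have uniform size and vary continuously in $C^1$, and their tangent vectors contract at a uniform exponential rate. If $E(x)$ is the whole stable space and $C,\kappa>0$, then
\[
\{y:\ d(f^nx,f^ny)\le C\e^{-\kappa n}\text{ for all }n\ge0\}
\]
lies in a compact subset of $W(x)$.
\item[(P2)] A null set meets almost every leaf in a set of zero leaf volume. If $Z$ is a null subset of a smooth submanifold of dimension $3-j$, then almost no leaf meets that submanifold transversally at a point of $Z$. Within a block, holonomies between nearby uniform transversals have Jacobians bounded above and below.
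\item[(P3)] Suppose that all exponents are non-zero on $\Omega$ and that all powers of $f$ are ergodic for $m$. Then $(f,m)$ is Bernoulli. Moreover, a measurable function that is essentially constant on almost every stable leaf is constant almost everywhere. Indeed, it is measurable for the Pinsker algebra \cite[Theorem B]{LY}, which is trivial.
\end{enumerate}

\subsection{The stable direction}

By (C1), $Df$ preserves the cone $\{Q>0\}$ and $Df^{-1}$ preserves $\{Q<0\}$. For compact $K\subset\Omega$ there is $c_K\in(0,1)$ such that $Q(Df\,v)\ge aQ(v)+c_K|v|^2$ over $K$. Since $|Q(v)|\le|v|^2$ and $a\le1$, it follows that
\begin{equation}\label{eq:contr}
Q(Df\,v)\le0\quad\Longrightarrow\quad
q(Df\,v)^2\le a\,(1-c_K\mathbf 1_K)\,q(v)^2\quad\text{and}\quad c_K\mathbf 1_K|v|^2\le q(v)^2 .
\end{equation}

\begin{lemma}\label{lem:split}
For almost every $x\in\Omega$ we have $\lambda_3<\min\{0,\lambda_2\}$. The form $Q$ is negative on the Oseledets line $E^s(x)$ of $\lambda_3$, and positive definite on the sum $E^u(x)$ of the other Oseledets spaces. The leaf $W^s(x)$ tangent to $E^s(x)$ is a curve in $\Omega$ of infinite length, along which $Q<0$. If $\lambda_2(x)>0$, the unstable surface $W^u(x)$ lies in $\Omega$ and $Q$ is positive definite on its tangent planes.
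\end{lemma}

At this stage we do not claim that $E^u$ is expanded.

\begin{proof}
Almost every orbit visits some compact $K\subset\Omega$ with positive frequency. Let $\alpha\le0$ be the Birkhoff average of $\frac12\log a$. Frequencies and averages agree in the two time directions almost everywhere. We compute exponents along the times of visits to $K$.

The closed cones $(Df^n(x))^{-1}\{Q\le0\}$ are nested, so they contain a common vector $e\ne0$, and $Q(e)<0$. By \eqref{eq:contr}, the exponent of $e$ is at most $\alpha-\beta_0$ for some $\beta_0=\beta_0(x)>0$. By (C1), every vector with $Q>0$ has exponent at least $\alpha$. This applies to the plane $\{\dd\eta=0\}$, which is complementary to $e$. Hence $\lambda_3<\alpha\le\lambda_2$ and $E^s=\R e$. If $v\neq0$ and $Q(v)\le0$, then \eqref{eq:contr} shows that the backward exponent of $v$ is at least $-\alpha+\beta_0>-\lambda_2$. So $v\notin E^u$.

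Let $y\in W^s(x)$, and consider the return times of $x$ to a block in $\Omega$. At large such times, $f^ny$ lies in $W^s_\loc(f^nx)$ and is close to $f^nx$. It thus belongs to $\Omega$, and $Q<0$ on the tangent line there. Pulling back gives the same at $y$. The proof for $W^u(x)$ is identical.

Every point of $W^s(x)$ visits a compact neighbourhood of $K$ infinitely often. By \eqref{eq:contr}, $q$ decreases to zero along the iterates of every tangent vector of $W^s(x)$. If $W^s(x)$ had finite $q$-length, that of $W^s(f^nx)$ would tend to zero by dominated convergence. This contradicts recurrence to a block.
\end{proof}

\subsection{Walls and ergodicity}

\begin{lemma}\label{lem:wall}
There is a set $\mathcal A\subset\Omega$ of positive measure such that, for almost every $x\in\mathcal A$, we have $\lambda_2(x)\ge1$ and $W^u(x)$ contains a wall.
\end{lemma}

\begin{proof}
Let $R=G(V_\varrho)$. Put $\beta=\log(\Lambda/\sqrt2)$ on $R$ and $\beta=\frac12\log a_0$ elsewhere. Since $m(R)\ge\varrho^3$, condition \eqref{eq:large} gives $\int\beta\,\dd m>1$. By the maximal ergodic theorem, the set
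\[
\mathcal A=\Bigl\{x:\ \sum_{j=0}^{n-1}\beta(f^{-j}x)\ge n\ \text{ for all }n\ge1\Bigr\}
\]
has positive measure. Every $x\in\mathcal A$ lies in $R$, and its backward orbit visits $R$ infinitely often. For $v\in E^u(x)$, conditions (C1) and (C2) give $q(Df^{-n}v)\le\e^{-n}q(v)$. At visits to $R$ we also have $|Df^{-n}v|\le\sqrt2\,q(Df^{-n}v)$. Hence $\lambda_2(x)\ge1$.

Let $\gamma$ be a path in $W^u(x)$ starting at $x$, of length at most $\varrho/2$, and let $\ell_n$ be the $q$-length of $f^{-n}\gamma$. We claim that
\begin{equation}\label{eq:ell}
\ell_n\le\frac\varrho2\exp\Bigl(-\sum_{j<n}\beta(f^{-j}x)\Bigr)\le\frac\varrho2\,\e^{-n}.
\end{equation}
Assume this for some $n$. If $f^{-n}x\notin R$, the next step follows from (C1). If $f^{-n}x\in R$, then $G^{-1}f^{-n}\gamma$ starts in $V_\varrho$. As long as it stays in $V_{2\varrho}$, its length is at most $\sqrt2\,\ell_n<\varrho$ by (C2). It therefore never leaves $V_{2\varrho}$. Now (C2) applies along the whole path and gives the next step.

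Choose $n$ large with $f^{-n}x$ in a block. By \eqref{eq:ell}, all these paths lie in $f^nW^u_\loc(f^{-n}x)$. So the closed intrinsic ball of radius $\varrho/2$ about $x$ in $W^u(x)$ is compact. The case $n=0$ of the argument places this ball in $G(V_{2\varrho})$. Its tangent vectors thus satisfy $|v|^2<2Q(v)$, that is, $\sqrt3\,|\dd\eta(v)|<|v|_\perp$.

Follow the curve $\dd z=0$ in this surface for length $6r_0$. The coordinate $\xi$ varies by more than $4r_0$. By \eqref{eq:escape}, the curve contains a point whose projection is at distance at least $2r_0$ from $P$. Since $7r_0<\varrho/2$, the surface contains a wall centred at that point.
\end{proof}

\begin{lemma}\label{lem:cross}
Let $Z\subset\Omega$ be a null set. There is a wall $\cW$, contained in an unstable leaf, such that almost every leaf $W^s(x)$ crosses $\cW$ in both directions at points outside $Z$.
\end{lemma}

\begin{proof}
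By Lemma \ref{lem:wall} and (P2), some unstable leaf contains a wall $\cW$ with $\cW\cap Z$ of zero area. For almost every $x$, the curve $W^s(fx)$ has infinite length and $Q<0$ along it. By \eqref{eq:escape} it cannot stay within distance $2r_0$ of $P\times\T$, so it contains an arc of length $r_0$ in $S_0\times\T$. By (C3), $W^s(x)$ crosses $\cW$ in both directions. By (P2), almost no leaf crosses it at a point of $Z$.
\end{proof}

\begin{proposition}\label{prop:erg}
The system $(f,m)$ is Bernoulli and $\lambda_2\ge1$. In particular, $W^s$ is the full stable leaf and \textup{(P3)} applies.
\end{proposition}

\begin{proof}
Fix $k\ge1$ and $\varphi\in C(M)$. Let $\varphi^\pm$ be the forward and backward Birkhoff averages of $\varphi$ under $f^k$. They exist and agree outside a null set $Z$. Take $\cW$ from Lemma \ref{lem:cross}. Since $\varphi^-$ is constant on unstable leaves, $\varphi^+$ is constant on $\cW\setminus Z$. Since $\varphi^+$ is constant on the leaves $W^s(x)$, it is constant almost everywhere. Thus $f^k$ is ergodic for every $k$. Lemma \ref{lem:wall} now gives $\lambda_2\ge1$ almost everywhere, and (P3) gives the Bernoulli property.
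\end{proof}

\subsection{Conditional exponential growth}

In the next statement, norms and distances are Riemannian.

\begin{proposition}\label{prop:growth}
Suppose that $f=\phi_1$ for a smooth one-periodic divergence-free velocity, and let $0<\lambda<\lambda_2$. There is a measurable $c:\Omega\to(0,1]$ such that, for every $B_0\in L^1$ and $t\ge0$,
\[
\|B(t)\|_{L^1(\phi_t\Omega)}\ge\e^{\lambda t}\|B_0\|_*,\qquad \|B_0\|_*:=\int_\Omega c(x)\dist(B_0(x),E^s(x))\,\dd x .
\]
\end{proposition}

\begin{proof}
By Oseledets' theorem, the minimal expansion of $Df^n(x)$ on $E^u(x)$ has exponent $\lambda_2$. The angle between $E^u$ and $E^s$ decays at most subexponentially along almost every orbit. Also, $D\phi_\tau$ and its inverse are bounded for $0\le\tau\le1$. Hence
\[
\|D\phi_t(x)v\|\ge c(x)\,\e^{\lambda t}\dist(v,E^s(x))\qquad\text{for all }v\text{ and }t\ge0,
\]
with $c(x)>0$ almost everywhere. Integrate, using \eqref{eq:cauchy} and preservation of volume.
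\end{proof}

\section{Triviality of the stable kernel}\label{s:kernel}

The following proposition shows that the seminorm $\|\cdot\|_*$ is a norm on divergence-free fields.

\begin{proposition}\label{prop:kernel}
If $B\in L^1_\loc(\Omega)$ is divergence-free in $\Omega$ and $B(x)\in E^s(x)$ almost everywhere, then $B=0$.
\end{proposition}

The line field $E^s$ is only known to be measurable, so we must first check that curves tangent to it follow its leaves.

\begin{lemma}\label{lem:curve}
There is a Borel set $\mathcal R\subset\Omega$ of full measure with the following property. Let $\gamma$ be a Lipschitz path in $\Omega$, defined on a compact interval, with $\gamma(t)\in\mathcal R$ and $\gamma'(t)\in E^s(\gamma(t))$ for almost every $t$. If $\gamma$ passes through $x\in\mathcal R$, then it lies in a compact arc of $W^s(x)$.
\end{lemma}

\begin{proof}
Fix a compact $K\subset\Omega$ with $m(K)>0$, and a compact neighbourhood $K'\subset\Omega$ of $K$. Let $\mathcal R$ be an invariant set of full measure on which (P1) and Lemma \ref{lem:split} hold, and whose orbits visit $K$ with frequency $m(K)$.

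Let $\ell_n$ be the $q$-length of $f^n\gamma$. By \eqref{eq:contr} and dominated convergence, $\ell_n$ decreases to zero. Suppose that $n$ is large and $f^nx\in K$. Any part of $f^n\gamma$ inside $K'$ has length at most $c_{K'}^{-1/2}\ell_n$, so the path cannot leave $K'$. Hence $\ell_{n+1}\le(1-c_{K'})^{1/2}\ell_n$.

These times have positive frequency, so $\ell_n$ decays exponentially. At these times the Riemannian diameter of $f^n\gamma$ is therefore exponentially small. The gaps between them are $o(n)$ and $f$ is Lipschitz on $M$. Thus the diameter is at most $C\e^{-\kappa n}$ for all $n$, with some $\kappa>0$. Now apply (P1).
\end{proof}

\begin{lemma}\label{lem:orient}
Let $B$ be as in Proposition \ref{prop:kernel}. On almost every stable leaf, either $B=0$ almost everywhere, or the leaf has an orientation for which $B$ is non-zero and positively oriented almost everywhere. For almost every $x$ with $B(x)\neq0$, the second case holds for $W^s(x)$, and $B(x)$ itself is positively oriented.
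\end{lemma}

\begin{proof}
Fix a Borel representative of $B$. Cover $\Omega$ by countably many open balls $U$, each relatively compact in a larger ball of a volume-preserving chart. Near $\overline U$ we can write $B=\curl A$ with $A\in L^1$. Cutting off $A$ gives a compactly supported divergence-free field $\widetilde B\in L^1(\R^3)$ equal to $B$ near $\overline U$. We may assume $\widetilde B\ne0$.

The measure $\mu=|\widetilde B|\,\dd x/\|\widetilde B\|_{L^1}$ is a stationary solution of the continuity equation with the bounded velocity $b=\widetilde B/|\widetilde B|$; here norms are those of the chart. The superposition principle \cite[Theorem 8.2.1]{AGS} gives, for each integer $T\geq2$, a probability measure on the Lipschitz solutions $\gamma:[-T,T]\to\R^3$ of $\gamma'=b(\gamma)$, under which $\gamma(t)$ has law $\mu$ for every $t$. By Fubini's theorem, almost every path spends zero time in any prescribed $\mu$-null set. There is also $t_0\in[-1,1]$ at which almost every path is differentiable and satisfies the equation.

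So for almost every $x\in U$ with $B(x)\ne0$ there is such a path with $\gamma(t_0)=x\in\mathcal R$. Restrict it to the closure of the largest interval about $t_0$ on which it stays in $U$. By Lemma \ref{lem:curve}, the restriction lies in a compact arc of $W^s(x)$.

We claim that the path never turns back. Let $s$ be arclength on that arc, and let $s(t)$ be the position of $\gamma(t)$. Then $s'(t)=\sigma(s(t))$ for almost every $t$, where $\sigma$ is a Borel function with values $\pm1$. If $F$ is a primitive of $\sigma$, then $(F\circ s)'=1$ almost everywhere. Hence $s(t)$ is injective, and so monotone.

Let $T\to\infty$. We conclude that, for almost every $x\in U$ with $B(x)\ne0$, the field $B$ is non-zero almost everywhere on the component of $W^s(x)\cap U$ through $x$, with the orientation given by $B(x)$. By (P2), on almost every leaf $W$ this holds at almost every point where $B\neq0$, for all balls $U$ at once. The stated alternative then holds on each component of each $W\cap U$. These components form an open cover of the connected curve $W$. Overlapping components have the same type and the same orientation, which proves the lemma.
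\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:kernel}]
Suppose that $B\ne0$. The push-forward $f_*B$ satisfies the same hypotheses. By Lemma \ref{lem:orient}, the functions $\mathbf 1_{\{B\ne0\}}$ and $\operatorname{sign}\langle B,f_*B\rangle$ are essentially constant on almost every stable leaf. By (P3) they are constant. Thus $\sigma=B/|B|$ is defined almost everywhere, and $f$ either preserves or reverses its direction. In both cases $f^2$ preserves it.

By Lusin's theorem, there is a compact $K\subset\Omega$ with $m(K)>1/2$ on which $\sigma$ is continuous and $Q(\sigma)<0$. Outside a null set $Z$, each point $y$ has the following properties:
\begin{enumerate}
\item[(i)] $Q(\sigma(y))<0$, and $Df^{-2n}\sigma(y)$ is a positive multiple of $\sigma(f^{-2n}y)$ for all $n\ge0$;
\item[(ii)] the points $f^{-2n}y$ lie in $K$ with frequency $m(K)$;
\item[(iii)] $\sigma(y)$ agrees with the orientation of $W^s(y)$ from Lemma \ref{lem:orient}.
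\end{enumerate}
Take the wall $\cW$ given by Lemma \ref{lem:cross} for this $Z$.

Let $y,y'\in\cW\setminus Z$, and join them by a path $\gamma$ in $\cW$. By (ii), both $f^{-2n}y$ and $f^{-2n}y'$ lie in $K$ for infinitely many $n$. For large such $n$, the path $f^{-2n}\gamma$ is very short and lies in a single flat chart. By uniform continuity on $K$, the function $\dd\eta(\sigma)$ has the same sign at its two endpoints.

The cone $\{Q<0\}$ has two halves, distinguished by the sign of $\dd\eta$. The map $Df^{-2n}$ sends the two halves into opposite halves. Which half goes to which depends continuously on the base point, and so is constant along $\gamma$. By (i), $\dd\eta(\sigma(y))$ and $\dd\eta(\sigma(y'))$ have the same sign.

Hence $\dd\eta(\sigma)$ has one sign on $\cW\setminus Z$. On the other hand, almost every stable leaf crosses $\cW\setminus Z$ in both directions. By (iii), $\dd\eta(\sigma)$ has opposite signs at the two crossings. This is a contradiction.
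\end{proof}

\section{The velocity fields and proofs of Theorems \ref{thm:main} and \ref{thm:domain}}\label{s:real}

By Propositions \ref{prop:erg}, \ref{prop:growth} and \ref{prop:kernel}, it remains to find velocities whose time-one maps satisfy the cone condition, with $\Omega$ of full measure in $\T^3$ or in $O$.

\subsection{The smooth structure at the cone points}\label{s:chart}

Let $p\in P$ and $n=n_p$. Take $\psi$ to be a fixed function of $r/\eps$, equal to $(r/\eps)^{2n/(n+2)}$ for $r\le\eps/2$. The $\omega$-area of the $\eps$-disc is $O(\eps^2)$, so the total area is at most $2$ for small $\eps$. Define
\[
I=\frac n2\int_0^r\frac{s\,\dd s}{\psi(s)},\qquad\Theta=\frac{2\theta}n,\qquad \zeta=\sqrt{2I}\,\e^{i\Theta},
\]
and use $\zeta$ as a smooth chart at $p$. Then $\omega=\dd I\wedge\dd\Theta$ is the standard area form in this chart. Near $p$, up to positive constant factors,
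\begin{equation}\label{eq:chart}
r=|\zeta|^{(n+2)/2},\qquad\psi=|\zeta|^n,\qquad\xi\eta=|\zeta|^2\operatorname{Im}\zeta^n .
\end{equation}
The field $\psi X$ is Hamiltonian for $\omega$, with Hamiltonian $\xi\eta$, which is a polynomial in this chart. So $G$ extends to a smooth area-preserving diffeomorphism of $S$ that fixes $P$.

\subsection{An analytic field on the torus}

Let $S$ be the torus, with the above structure at every point of $P$. By Moser's theorem \cite{Moser}, we may identify $(S,\omega)$ with $\T^2$ and a multiple of Lebesgue measure. Then $\Omega=\T^3\setminus\Sigma$, where $\Sigma=P\times\T$. Put $J=2\max_pn_p$.

\begin{lemma}\label{lem:stable}
Let $f$ be a smooth volume-preserving diffeomorphism of $\T^3$ that has the same $J$-jet as $f_0$ at every point of $\Sigma$. If $f$ is sufficiently $C^{J+1}$-close to $f_0$, then it satisfies the cone condition.
\end{lemma}

\begin{proof}
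The map $f$ fixes $\Sigma$ pointwise, so it preserves $\Omega$. Conditions (C2) and (C3) follow from Proposition \ref{prop:cone}. On any fixed compact subset of $\Omega$, (C1) follows from the strict inequality for $f_0$. It remains to prove (C1) near a circle $\{p\}\times\T$, where $f_0=G^2$.

Let $\|\cdot\|$ be the Euclidean norm of the chart $(\zeta,z)$. By \eqref{eq:chart}, $|v|^2\ge c|\zeta|^n\|v\|^2$. The coefficients of $\dd\xi^2-\dd\eta^2$ are smooth away from $\zeta=0$ and homogeneous of degree $n\ge1$. So $Q$ has Lipschitz coefficients in this chart.

During the time $\log\Lambda$, the flow of $\psi X$ changes $|\zeta|$ and the flat norms of horizontal tangent vectors by bounded factors. By \eqref{eq:var}, Lemma \ref{lem:G} therefore holds near the circle with $c(x)=c_1|\zeta|^n$. Taking $a=1-\frac12c_1|\zeta|^n$, we get
\[
Q(Df_0v)-aQ(v)\ge\tfrac12c_1|\zeta|^n|v|^2\ge c|\zeta|^{2n}\|v\|^2 .
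\]
By Taylor's formula and the Lipschitz bound on $Q$,
\[
|Q(Df\,v)-Q(Df_0v)|\le C\|f-f_0\|_{C^{J+1}}\,|\zeta|^J\|v\|^2 .
\]
Since $J\ge2n$, the second quantity is smaller than the first when $f$ is close to $f_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Step 1: a smooth velocity.} The map $G$ of $\T^2$ is homotopic to $g$, hence to the identity. By \cite{EE} and Moser's theorem, it is smoothly isotopic to the identity through area-preserving maps. So there is a smooth one-periodic divergence-free field $v_0(t,x_1,x_2)$ that vanishes for $t\in[\frac13,\frac23]$, and whose flow over each of $[0,\frac13]$ and $[\frac23,1]$ is $G$.

The map $h$ is the time-one map of a divergence-free field. This field has a vector potential compactly supported in $(U_1\cup U_2)\times\T$: the rotation is supported in a ball, and the shear has $\int\vartheta=0$. Hence there is a smooth potential $A_0(t,x)$, one-periodic in $t$ and compactly supported in $(\frac13,\frac23)\times(U_1\cup U_2)\times\T$ over one period, such that the time-one map of
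\[
u_0=(v_0,0)+\curl A_0
\]
is $f_0$.

\emph{Step 2: approximation of the horizontal part.} Consider the finite-dimensional manifold of $J$-jets, at the points of $P$, of area-preserving local diffeomorphisms. Let $j(v)$ be the point of this manifold determined by the time-one map of $v$.

The differential of $j$ at $v_0$ is onto. Indeed, any collection of divergence-free $J$-jets at $P$ is realised by a Hamiltonian field $Y$ on $\T^2$. Let $\chi(t)$ equal $0$ near $t=0$ and $1$ near $t=1$. Precomposing the flow of $v_0$ with $\exp(s\chi(t)Y)$ gives a smooth family of periodic velocities with time-one maps $G^2\circ\exp(sY)$.

Divergence-free trigonometric polynomials in $(t,x_1,x_2)$ are dense among smooth periodic divergence-free fields. So finitely many of them are mapped by the differential of $j$ to a basis. By the inverse function theorem with a parameter, any field close to $v_0$ can be corrected by a small combination of these to achieve $j(v)=j(v_0)$. We obtain divergence-free trigonometric polynomials $v$, arbitrarily $C^\infty$-close to $v_0$, with $j(v)=j(v_0)$.

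\emph{Step 3: approximation of the remaining part.} Fix such a $v$. For $p\in P$, let $p(t)=(p_1(t),p_2(t))$ be the trajectory of $v$ starting at $p$. It is analytic, and it is one-periodic in $\T^2$ because the time-one map fixes $p$. Put
\[
\Pi(t,x)=\prod_{p\in P}\bigl(2-\cos2\pi(x_1-p_1(t))-\cos2\pi(x_2-p_2(t))\bigr)^{J+1}.
\]
For $t\in[\frac13,\frac23]$ the point $p(t)$ is close to $p$, so $\Pi>0$ on $\supp A_0$. Let $A$ be a trigonometric polynomial in $(t,x)$ approximating the smooth field $A_0/\Pi$, and set
\[
u=(v,0)+\curl(\Pi A).
\]
This field is analytic, divergence-free and one-periodic, and it has finitely many spatial Fourier modes. By choosing first $v$ and then $A$, we can make it arbitrarily $C^\infty$-close to $u_0$.

The term $\curl(\Pi A)$ has zero $J$-jet on the moving circles $\{p(t)\}\times\T$. Along $\Sigma$, the time-one map $f$ of $u$ therefore has the same $J$-jet as that of $(v,0)$. This is the jet of $G^2=f_0$. By Lemma \ref{lem:stable}, $f$ satisfies the cone condition. Propositions \ref{prop:erg}, \ref{prop:growth} and \ref{prop:kernel} prove the theorem for $p=1$, and H\"older's inequality gives the other exponents.
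\end{proof}

\subsection{A smooth field in any domain}

\begin{proof}[Proof of Theorem \ref{thm:domain}]
Let $S$ be the sphere. Fix $p_0\in P$, and use Section \ref{s:chart} at the other three points. At $p_0$ we allow a more flexible profile.

Fix a small $I_0>0$. Let $\rho$ be a smooth probability density on $(0,\infty)$ that vanishes for $I\ge I_0$, has mean $I_0/2$, and gives positive mass to every interval $(0,I)$. Put
\[
b(I)=2\int_0^I(I-s)\rho(s)\,\dd s,\qquad r=\sqrt{2b(I)},\qquad\psi=\tfrac12b'(I),\qquad\Theta=2\theta .
\]
Then $\psi$ is an allowed profile, with $\eps=\sqrt{2I_0}$. We have $\omega=\dd I\wedge\dd\Theta$, and the Hamiltonian of $\psi X$ is $b(I)\sin\Theta$. For $I\ge I_0$ we have $b(I)=2I-I_0$. So if we use $(I,\Theta)$ as coordinates near $p_0$, the surface $S_*=S\setminus\{p_0\}\cong\R^2$ and its area form do not depend on $\rho$.

Give $O$ any complete metric. The complement of the cut locus of a point is an open set of full measure, diffeomorphic to $\R^3$. Removing a line leaves an open set $O'\cong\R^2\times\T$ of full measure in $O$. It has one end and finite volume. By the theorem of Greene and Shiohama \cite{GS}, two volume forms of equal finite mass on such a manifold are diffeomorphic. So there is a diffeomorphism $\Phi:S_*\times\T\to O'$ that carries $\omega\wedge\dd z$ to a multiple of the volume. We fix $\Phi$ before choosing $\rho$.

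Let $Y$ be the Hamiltonian field of $\chi(I)b(I)\sin\Theta$. Here $\chi$ is a fixed cut-off, equal to $1$ for $r\le r_0$ and supported in $r<2r_0$. Over the shell $2^{-j-1}\le I\le2^{-j}$, the $C^j$ norm of $\Phi_*Y$ is at most $C_j$ times the $C^{j+1}$ norm of $b$ on that interval, with $C_j$ independent of $\rho$.

Take $\rho$ to be a sum, over large $j$, of bumps supported in $(2^{-j-1},2^{-j})$, plus one bump near $I_0/2$ that adjusts the mass and the mean. If the heights of the small bumps decrease fast enough, the above $C^j$ norms tend to zero. Then all derivatives of $\Phi_*Y$ tend to zero at $\partial O'$. Its extension by zero is therefore a smooth divergence-free field on $M$.

Near $p_0$, the map $G$ agrees with the time-$\log\Lambda$ map of $Y$. The two differ by a compactly supported area-preserving diffeomorphism of $S_*$. By the theorems of Smale \cite{Smale} and Moser, this diffeomorphism is generated by a compactly supported, time-dependent, divergence-free field. The map $h$ is generated by a compactly supported field as well.

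Run these flows one after another, with smooth switching in time, and transport them by $\Phi$. We get a smooth one-periodic divergence-free velocity on $M$ that vanishes outside $O'$. Its time-one map is $f_0$ on $\Phi(\Omega)$, which has full measure in $O$. Propositions \ref{prop:cone}, \ref{prop:growth} and \ref{prop:kernel} complete the proof.
\end{proof}

\section{Exponential decay and proof of Theorem \ref{thm:decay}}\label{s:decay}

We adapt the stream-function construction of \cite[Section 5]{NF}, replacing the flat discs used there by Pesin stable discs.

\begin{proof}[Proof of Theorem \ref{thm:decay}]
We may assume that the period is one. Let $f=\phi_1$. Where $\lambda_2<0$, the stable leaves are two-dimensional. Choose a block of positive measure in this set, and a small volume-preserving chart at a density point of the block.

By (P1), the local stable discs of nearby points of the block contain pairwise disjoint graphs
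\[
\{(s,w_\tau(s)):s\in\Delta\},\qquad w_\tau(0)=\tau\in\mathcal T,
\]
whose union has positive volume. Here $\Delta\subset\R^2$ is a disc, $\mathcal T\subset\R$ is compact, and the slopes are uniformly bounded. All tangent vectors of these graphs satisfy $\|Df^nv\|\le C\e^{-\kappa n}\|v\|$.

By (P2), the holonomy $\tau\mapsto w_\tau(s)$ has a Jacobian $\rho(s,\tau)$ bounded above and below. So the volume on the union of the graphs is $\rho(s,\tau)\,\dd s\,\dd\tau$. Choose a non-zero $\Psi\in C_c^\infty(\Delta)$ and define
\[
B_0(s,w_\tau(s))=\frac{1}{\rho(s,\tau)}\bigl(\nabla^\perp\Psi(s),\ \nabla^\perp\Psi(s)\cdot\nabla w_\tau(s)\bigr),
\]
with $B_0=0$ elsewhere. This field is bounded, non-zero and tangent to the graphs. For every smooth function $\varphi$,
\[
\int B_0\cdot\nabla\varphi\,\dd x=\int_{\mathcal T}\int_\Delta\nabla^\perp\Psi(s)\cdot\nabla_s\bigl[\varphi(s,w_\tau(s))\bigr]\,\dd s\,\dd\tau=0 .
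\]
So $B_0$ is divergence-free. Since $D\phi_t$ is bounded over one period, \eqref{eq:cauchy} gives
\[
\|B(t,\phi_t(x))\|\le C\e^{-\kappa t}\|B_0(x)\|
\]
almost everywhere, and all the $L^p$ estimates follow.

Finally, time reversal replaces $f$ by $f^{-1}$, and so changes the sign of the middle exponent. For the fields of Theorems \ref{thm:main} and \ref{thm:domain}, the reversed middle exponent is at most $-1$ almost everywhere in $\Omega$, by Proposition \ref{prop:erg}. The chart above may then be chosen inside $\Omega$.
\end{proof}

\end{document}
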